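\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\X}{\mathsf{X}}
\newcommand{\Y}{\mathsf{Y}}
\newcommand{\tY}{\widetilde{\mathsf{Y}}}
\newcommand{\U}{\mathsf{U}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\Si}{\mathsf{S}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\bL}{\mathsf{L}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\hH}{\widehat{\mathsf{H}}}
\newcommand{\cO}{\mathcal{O}}
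\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title{Formal neighbourhoods and Bondal's conjecture on projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bondal's conjecture predicts that the locus where a Poisson structure on a Fano manifold has rank at most $2k$ has dimension at least $2k+1$. We prove this bound on projective spaces, in every dimension and every rank, apart from two situations: the zero locus contains an abelian variety translated by the modular vector field, or a $\CC^*$ of symmetries fixes a linear subspace of dimension $2k+5$. No assumption is made on the symplectic leaves, on the isotropy Lie algebras, or on the singularities of the degeneracy loci. The main step shows that, along a minimal counterexample, the semisimple parts of Hamiltonian vector fields glue to a global linear vector field, up to a correction given by a holomorphic one-form.
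\end{abstract}

\section{Introduction}

This paper concerns the degeneracy loci
\[
\D_{2k}=\{x\in\X \mid \operatorname{rank}\pi(x)\le 2k\}
\]
of a holomorphic Poisson structure $\pi$ on a complex manifold $\X$. Our results are motivated by the following conjecture, which arose from the study of noncommutative deformations of projective spaces.

\begin{conjecture}[Bondal \cite{Bondal}]\label{conj}
If $\X$ is Fano and $0\le 2k<\dim\X$, then $\dim \D_{2k}\ge 2k+1$.
\end{conjecture}

\subsection{Degeneracy loci on projective spaces}

Polishchuk \cite{Polishchuk} used Bott's vanishing theorem to treat the largest proper degeneracy locus; see also \cite{Beauville}. Gualtieri and Pym \cite{GP} proved the case $2k=\dim \X-4$, and Druel, Pereira, Pym and Touzet \cite{DPPT2} the case $2k=\dim\X-5$. Together these results settle the conjecture up to dimension five. In \cite{DPPT1}, the latter authors used their theory of foliations with trivial canonical class to show that $\D_0\neq\emptyset$ up to dimension seven. Aza \cite{Aza} shows that if $\D_{2k-2}\ne\D_{2k}$, then at least one of the two satisfies the bound.

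We work on $\PP^n$, with no restriction on $n$ or $k$. Recall that the modular vector field of $\pi$ is defined locally, up to Hamiltonian vector fields. It therefore restricts to a global vector field $\zeta$ on the zero locus $\D_0$.

\begin{definition}
A \emph{modular abelian variety} is an abelian variety $\M\subseteq\D_0$ on which $\zeta$ is tangent and nonzero. We call $\pi$ \emph{elliptic} if it has one.
\end{definition}

For instance, a Poisson structure on $\PP^2$ is elliptic exactly when it vanishes on a smooth cubic curve and is nonzero. Our first main result is proved in Section~\ref{sec:bondal}.

\begin{theorem}\label{thm:main}
Let $\pi$ be a Poisson structure on $\PP^n$, and let $0\le 2k<n$. Suppose that
\begin{enumerate}
\item $\pi$ is not elliptic, and
\item no subgroup $\CC^*\subseteq\Aut(\PP^n,\pi)$ fixes pointwise a linear subspace of dimension $2k+5$.
\end{enumerate}
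Then $\dim\D_{2k}\ge 2k+1$. More generally, $\dim(\W\cap\D_{2k})\ge 2k+1$ for every strong Poisson subvariety $\W\subseteq \PP^n$ of dimension greater than $2k$.
\end{theorem}

Here, as in \cite{GP}, a subvariety is \emph{strong} if every germ of Poisson vector field is tangent to it.

\begin{corollary}\label{cor:main}
Conjecture~\ref{conj} holds for $(\PP^n,\pi)$ and all $k$ in each of the following cases:
\begin{enumerate}
\item $\pi$ is not elliptic, and the identity component of $\Aut(\PP^n,\pi)$ is unipotent (for instance, trivial);
\item a maximal torus of $\Aut(\PP^n,\pi)$ is one-dimensional, and its fixed locus consists of points and lines.
\end{enumerate}
\end{corollary}

\subsection{Poisson subvarieties with small boundary}

If the conjecture fails for some $k$, then a minimal strong subvariety of dimension greater than $2k$ has the following property.

\begin{definition}
An irreducible strong Poisson subvariety $\Y$, on which $\pi$ has generic rank $2r>0$, has \emph{small boundary} if all of its proper strong subvarieties have dimension at most $2r-2$.
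\end{definition}

Such subvarieties are known not to exist in a Fano manifold in two cases: when the modular vector field is tangent to the leaves of $\Y$ \cite{GP}, and when the symplectic foliation of $\Y$ carries a closed strongly directed positive current \cite[Proposition 4.1]{DPPT2}. The difficulty lies in the remaining case, where the leaves can have large codimension and need not admit a transverse invariant measure. Our second main result applies there.

\begin{theorem}\label{thm:dichotomy}
Let $\Y\subseteq\PP^n$ have small boundary and generic rank $2r$. Then one of the following holds.
\begin{enumerate}
\item[\textup{(A)}] A resolution of $\Y$ carries a nonzero holomorphic one-form, and $\Y$ contains a modular abelian variety that is fixed pointwise by a maximal torus of $\Aut(\PP^n,\pi)$.
\item[\textup{(B)}] The linear span of $\Y$ has dimension at least $2r+3$, and it is fixed pointwise by a subgroup $\CC^*\subseteq \Aut(\PP^n,\pi)$.
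\end{enumerate}
\end{theorem}

We are not able to exclude (A) or (B), so Conjecture~\ref{conj} remains open in general, even on $\PP^n$. In particular, Theorem~\ref{thm:main} does not apply to the elliptic structures of Feigin and Odesskii \cite{FO}.

\subsection{Semisimple parts of Hamiltonian vector fields}

Theorem~\ref{thm:dichotomy} is deduced from the following identity, established in Section~\ref{sec:semisimple}. We write $\zeta_\mu$ for the modular vector field of a local volume form $\mu$.

\begin{theorem}\label{thm:identity}
Let $\Y\subseteq\PP^n$ have small boundary and generic rank $2r$. There exist a global Poisson vector field $\xi$ on $\PP^n$ and a holomorphic one-form $\alpha$ on a resolution of $\Y$ such that, for every local volume form $\mu$ on $\PP^n$,
\[
\xi=-\pi^\sharp\alpha\qquad\text{and}\qquad \dv_\mu\xi+\alpha(\zeta_\mu)=1\qquad\text{on }\Y\setminus\D_{2r-2}.
\]
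\end{theorem}

The idea is as follows. Since the tangent bundle of $\PP^n$ is ample, Bott's theorem forces the isotropy Lie algebras along $\Y$ to be non-unimodular, and to have no nonconstant invariant polynomials. The first property gives Hamiltonian vector fields that vanish on $\Y$ and have nonzero normal eigenvalues. Their semisimple parts, suitably normalized, differ from each other by Hamiltonian vector fields. The second property makes the corresponding Hamiltonians into a cocycle. We then trivialize its differential on the formal neighbourhood of a linear section of $\Y$.

The facts that we need about formal neighbourhoods are due to Hironaka--Matsumura \cite{HM} and Ogus \cite{Ogus}. The strategy of extending a transverse structure from a neighbourhood of a singular locus to all of $\PP^n$ is familiar from the theory of Kupka components of foliations; see for instance \cite{CLN}.

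To exploit the identity, we evaluate it at zeros of $\pi$. These are produced in Section~\ref{sec:zeros} by running the K\"ahler--Ricci flow on a leaf of a regular foliation.

\section{Conventions and preliminary results}

\subsection{Poisson structures}

Varieties are reduced and defined over $\CC$. Local constructions take place in the analytic topology, and we use GAGA without comment.

Let $(\X,\pi)$ be a Poisson manifold. We write $H_f=\pi^\sharp(df)=\{f,-\}$. The \emph{modular vector field} of a local volume form $\mu$ is the Poisson vector field given by $\zeta_\mu(f)=\dv_\mu H_f$; see \cite{Weinstein}. For an invertible function $h$ and a closed one-form $\eta$ we have
\begin{equation}\label{eq:modular}
\zeta_{h\mu}=\zeta_\mu-H_{\log h},\qquad \dv_\mu(\pi^\sharp\eta)=\eta(\zeta_\mu).
\end{equation}
For an arbitrary one-form $\eta$, both $\dv_\mu(\pi^\sharp\eta)-\eta(\zeta_\mu)$ and the Lie derivative of $\pi$ along $\pi^\sharp\eta$ are $\cO_\X$-linear expressions in $d\eta$.

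We call a closed subvariety \emph{modular} if all the $H_f$ and $\zeta_\mu$ are tangent to it. Strong subvarieties are modular, and the loci $\D_{2k}$ are strong. Both classes are closed under taking intersections, irreducible components and singular loci, because tangency means invariance under local flows.

\subsection{Isotropy and Bott vanishing}

Let $\U\subseteq\X$ be a locally closed Poisson submanifold on which $\pi$ has constant rank. Let $\cF$ be its symplectic foliation, of codimension $q$ in $\U$, and let $\cI$ be the ideal of $\U$. The bundle $\Omega^1_\X|_\U$ is a Lie algebroid, with anchor $\pi^\sharp$ and bracket $[df,dg]=d\{f,g\}$. The kernel
\[
\fg=\ker\left(\pi^\sharp:\Omega^1_\X|_\U\to\cT_\cF\right)
\]
is the bundle of \emph{isotropy Lie algebras}. There is an exact sequence
\begin{equation}\label{eq:isotropy}
0\to\cI/\cI^2\to\fg\to\cN_\cF^*\to0
\end{equation}
of bundles of Lie algebras, in which $\cN_\cF^*$ is abelian because $\pi|_\U$ is regular.

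The algebroid acts on $\fg$ by the bracket, and on $\omega_\X|_\U$ by $\nabla_\eta\mu=\eta(\zeta_\mu)\mu$. An action for which $\fg$ acts trivially descends to a partial connection along $\cF$.

\begin{lemma}[Bott]\label{lem:bott}
Let $\cL$ be a line bundle on $\U$ with a holomorphic partial connection along $\cF$. If $\Si\subseteq\U$ is a projective submanifold of dimension greater than $q$, then $\cL|_\Si$ is not ample.
\end{lemma}

\begin{proof}
The class $c_1(\cL)\in\HH^1(\U,\Omega^1_\U)$ vanishes in $\HH^1(\U,\Omega^1_\cF)$, so it comes from $\HH^1(\U,\cN^*_\cF)$. Its $(q+1)$-st power is therefore zero.
\end{proof}

\subsection{Formal neighbourhoods in projective space}

Let $\X=\PP^n$, and let $\Si\subseteq\X$ be a smooth connected closed subvariety with ideal $\cJ$. We write $\Si_l$ for the subscheme defined by $\cJ^l$, and we set
\[
\hH^j(\mathcal{E})=\varprojlim_l\HH^j(\Si_l,\mathcal{E}|_{\Si_l})
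\]
for a coherent sheaf $\mathcal{E}$. The second part of the next lemma follows from results of Ogus \cite{Ogus}; we give a direct proof.

\begin{lemma}\label{lem:formal}
Suppose that $\dim\Si\ge2$.
\begin{enumerate}
\item $\HH^0(\Si_l,\Omega^p_\X|_{\Si_l})=0$ for all $l,p\ge1$.
\item The restriction map $\hH^1(\Omega^1_\X)\to\HH^1(\Si,\Omega^1_\Si)$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
The normal bundle $\cN$ of $\Si$ is ample, being a quotient of $\cT_\X|_\Si$. Thus $\Sym^j\cN^*\otimes\Omega^p_\X$ has no nonzero sections on $\Si$ when $j+p>0$. This proves the first statement, and shows that $\HH^0(\Si_l,\cO)=\CC$.

Next we claim that $\hH^1(\cO(d))=0$ for $d<0$. The group $\HH^1(\Si,\Sym^j\cN^*(d))$ is dual to a direct summand of
\[
\HH^{\dim\Si-1}\left(\Si,\omega_\Si\otimes\Sym^{j-d}(\cN\oplus\cO(1))\right).
\]
By ampleness, the latter vanishes for all $j\ge0$ once $d\ll0$. So the claim holds for $d\ll0$. The derivatives with respect to the homogeneous coordinates send $\cJ^l(d)$ to $\cJ^{l-1}(d-1)$, and therefore induce maps
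\[
\partial_i:\hH^1(\cO(d))\to\hH^1(\cO(d-1))\qquad\text{with}\qquad \textstyle\sum_i x_i\partial_i=d.
\]
Hence vanishing in degree $d-1$ implies vanishing in degree $d$ whenever $d\ne0$, which proves the claim.

Inverse limits of finite-dimensional vector spaces are exact, so the Euler sequence gives an exact sequence
\[
\CC\to\hH^1(\Omega^1_\X)\to\hH^1(\cO(-1))^{\oplus (n+1)}=0.
\]
The image of $1\in\CC$ restricts to a nonzero multiple of $c_1(\cO_\Si(1))$, and the second statement follows.
\end{proof}

We also use two results of Hironaka and Matsumura \cite[Theorems 3.3 and 2.7]{HM}. First, every formal rational function along a connected positive-dimensional subvariety of a projective space is rational. Second, the same is true along the preimage of such a subvariety under a proper surjective morphism from an irreducible variety.

\section{Isotropy along a subvariety with small boundary}\label{sec:small}

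In this section and the next one we adopt the following notation:
\begin{itemize}
\item $\X=\PP^n$, and $\Y\subseteq\X$ has small boundary and generic rank $2r$;
\item $\U=\Y\setminus\D_{2r-2}$ and $q=\dim\Y-2r$;
\item $\tY\to\Y$ is the canonical resolution of singularities. It is a composition of blowups whose centres are preserved by local analytic automorphisms \cite{BM}.
\end{itemize}

\begin{lemma}\label{lem:constant}
A constructible subset of $\U$ that is preserved by the local flows of Poisson vector fields is either empty or equal to $\U$.
\end{lemma}

\begin{proof}
Either the subset or its complement in $\U$ has as its closure a proper strong subvariety of $\Y$. This closure is a union of symplectic leaves and has dimension less than $2r$. It therefore does not meet $\U$.
\end{proof}

In particular, $\U$ is smooth. Moreover, any constructible function on $\U$ that depends only on the isomorphism class of the Lie algebra $\fg_x$ is constant.

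Let $\Si$ be a general linear section of $\Y$ of codimension $2r-1$. Since $\dim(\Y\setminus\U)\le2r-2$, it is a connected projective submanifold of $\U$, of dimension $q+1$.

\begin{lemma}\label{lem:corank}
We have $q\ge2$, and $\Y$ is not a linear subspace.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:constant}, the modular vector field is either everywhere or nowhere tangent to $\cF$. In the first case $\omega_\X^{-1}|_\U$ has a partial connection along $\cF$, contrary to Lemma~\ref{lem:bott}. So it is nowhere tangent, and $q\ge1$.

Suppose that $q=1$. Then the one-form $\beta$ with kernel $\cT_\cF$ and $\beta(\zeta_\mu)=1$ is closed, because $[\zeta_\mu,H_f]=H_{\zeta_\mu(f)}$. Thus $\sqrt{-1}\,\beta\wedge\bar\beta$ is a closed strongly directed positive current on $\U$. By \cite[Proposition 4.1]{DPPT2}, such a current, together with the bound $\dim(\Y\setminus\U)\le 2r-2$, implies that $h^{0,2r}(\X)>0$. This is false on $\PP^n$.

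Finally, $\det\cT_\cF$ is trivial, so $\omega_\U^{-1}\cong\det\cN_\cF$ carries the Bott connection. By Lemma~\ref{lem:bott} it is not ample on $\Si$, so $\Y$ is not linear.
\end{proof}

\begin{lemma}\label{lem:extend}
For the formal completions along $\Si$, we have
\[
\hH^0(\cT_\X)=\HH^0(\X,\cT_\X)\qquad\text{and}\qquad\hH^0(\Omega^1_\Y)=\HH^0(\tY,\Omega^1_{\tY}).
\]
\end{lemma}

\begin{proof}
The subvariety $\Si$ is the preimage of a linear subspace of positive dimension under a finite linear projection $\Y\to\PP^{\dim\Y}$. By the results of Hironaka and Matsumura, a formal section of either sheaf is therefore a rational section, regular near $\Si$. Every divisor in $\X$, or in the normalization of $\Y$, meets $\Si$. So the section has no poles in codimension one.

This proves the first equality. In the second case we obtain a one-form on the smooth locus of the normalization, whose complement has codimension at least $q+2\ge3$. By Flenner's theorem \cite{Flenner}, a $p$-form on the smooth locus of a normal variety extends to any resolution when the singular locus has codimension at least $p+2$.
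\end{proof}

\begin{lemma}\label{lem:invariants}
For every $x\in\U$, the following hold.
\begin{enumerate}
\item The character $\tr\ad$ of $\fg_x$ is nonzero.
\item $(\Sym^j\fg_x)^{\fg_x}=0$ for all $j\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\tr\ad$ vanishes at one point of $\U$, it vanishes everywhere by Lemma~\ref{lem:constant}. Then $\det\fg^*$ has a partial connection along $\cF$. But $\fg^*|_\Si$ is a quotient of $\cT_\X|_\Si$, so it is ample. This contradicts Lemma~\ref{lem:bott}.

Similarly, the invariants in $\Sym^j\fg$ have constant rank, so they form a subbundle $\mathcal{E}$. The algebroid acts on $\fg$ by derivations, hence preserves $\mathcal{E}$, and $\fg$ acts trivially on $\mathcal{E}$. Thus $\det\mathcal{E}^*$ has a partial connection along $\cF$. Since $\mathcal{E}^*|_\Si$ is a quotient of the ample bundle $\Sym^j\cT_\X|_\Si$, Lemma~\ref{lem:bott} forces $\mathcal{E}=0$.
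\end{proof}

Let $\fr_x\subseteq\fg_x$ be the radical, that is, the orthogonal of $[\fg_x,\fg_x]$ for the Killing form. By Lemma~\ref{lem:constant}, the radicals form a subbundle $\fr\subseteq\fg$. A Levi factor maps to zero in any abelian quotient, so $\fr\to\cN^*_\cF$ is surjective and $\tr\ad$ is nonzero on $\fr_x$.

By Lie's theorem there are linear forms $\lambda_1,\dots,\lambda_N\in\fr_x^*$, the \emph{weights}, such that
\[
\det(z-\ad\theta\mid\fg_x)=\prod_i(z-\lambda_i(\theta))\qquad\text{for }\theta\in\fr_x.
\]
Let $\Lambda_x\subseteq\fr_x^*$ be their span over $\QQ$.

\begin{lemma}\label{lem:phi}
Locally on $\U$, the weights are holomorphic sections of $\fr^*$, and the spaces $\Lambda_x$ form a local system $\Lambda$. There is a morphism of local systems $\phi:\Lambda\to\QQ$ with $\phi(\lambda_1+\dots+\lambda_N)=1$.
\end{lemma}

\begin{proof}
The number of distinct weights is constant, so they can locally be chosen holomorphic.

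Fix $b\ge1$, and consider the number of integer vectors $m\in[-b,b]^N$ with $\sum m_i\lambda_i=0$ in $\fr_x^*$. This is the order of vanishing at $z=0$ of $\prod_m(z-\sum m_i\lambda_i)$, an expression that is symmetric in the weights. It is therefore a constructible function of $x$, and so it is constant. Each individual relation is a closed condition, so the set of relations is locally constant. Hence $\Lambda$ is a local system.

The monodromy of $\Lambda$ permutes the weights. It is therefore finite, and it fixes the nonzero element $\sum\lambda_i$. We obtain $\phi$ by averaging.
\end{proof}

\section{Gluing semisimple parts of Hamiltonian vector fields}\label{sec:semisimple}

This section is devoted to the proof of Theorem~\ref{thm:identity}. We fix $\phi$ as in Lemma~\ref{lem:phi} and an integer $l\ge3$. The ideal $\cI$ of $\U$ is Poisson, so
\[
\cA=\cO_\X/\cI^l
\]
is a sheaf of Poisson algebras on $\U$. Let $\Lambda_l\subseteq\Lambda$ be the finite set of sums of at most $2l$ weights. Repetitions and the empty sum are allowed.

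\subsection{The local construction}

\begin{definition}
A holomorphic function $f$ on a neighbourhood of $x\in\U$ in $\X$ is \emph{admissible at $x$} if $df|_\U$ is a section of $\fr$, and the map $\nu\mapsto\nu(df(x))$ is injective on $\Lambda_l$.
\end{definition}

Admissibility is an open condition on $x$, and admissible functions exist at every point. Indeed, take a general $\theta\in\fr_x$, and choose a local first integral $c$ of $\cF$ such that $dc(x)$ is the image of $\theta$ in $\cN_\cF^*$. Lift $dc$ to a section of $\fr$ with value $\theta$ at $x$. If $\tilde c$ extends $c$ to $\X$, this section differs from $d\tilde c|_\U$ by an element of $\cI/\cI^2$. It is therefore of the form $df|_\U$.

The normal eigenvalues of $H_f$ may vary along $\U$. We replace them by constants, using $\phi$.

\begin{lemma}\label{lem:local}
On the open subset of $\U$ where $f$ is admissible, there is a canonical operator $s_f:\cA\to\cA$ with the following properties.
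\begin{enumerate}
\item It is a derivation of both the product and the bracket.
\item Its image lies in $\cI/\cI^l$.
\item The induced $\cO_\U$-linear endomorphism of $\cI/\cI^2$ has trace one.
\end{enumerate}
Its formation is compatible with decreasing $l$.
\end{lemma}

\begin{proof}
Let $f$ be admissible at $x$, and let $D$ be the action of $H_f$ on $\cA$. The vector field $H_f$ vanishes on $\U$. Hence $D$ acts $\cO_\U$-linearly on $\cI^j/\cI^{j+1}=\Sym^j(\cI/\cI^2)$, through $\ad(df)$. Its eigenvalues there have the form $\nu(df)$, where $\nu$ is a sum of $j$ weights.

Choose coordinates $(y,w)$ with $\cI=(w)$, and grade $\cA$ by the degree in $w$. Then $D=D_0+D_+$, where $D_0$ is $\cO_\U$-linear of degree zero, and $D_+$ is a differential operator that raises the degree. If $z$ is different from all the $\nu(df)$, then $z-D$ is invertible, with inverse
\[
R(z)=\sum_{i<l}\left((z-D_0)^{-1}D_+\right)^i(z-D_0)^{-1}.
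\]
For $\nu\in\Lambda_l$, define
\[
P_\nu=\frac{1}{2\pi\sqrt{-1}}\oint R(z)\,dz,
\]
where the integral is taken over a small circle around $\nu(df(x))$. This is a differential operator with holomorphic coefficients near $x$. It is zero unless $\nu$ is a sum of fewer than $l$ weights.

Let $x'\in\U$ be close to $x$, and let $\fm\subset\cA_{x'}$ be the maximal ideal. The operator $D$ acts on the finite-dimensional algebras $\cA_{x'}/\fm^j$. Whenever $z-D$ is bijective on $\cA_{x'}$, it is surjective and hence bijective on these quotients. So $P_\nu$ induces on each of them the projection onto the generalized eigenspace of $D$ with eigenvalue $\nu(df(x'))$. Since $\bigcap_j\fm^j=0$, the $P_\nu$ are complementary projectors that depend only on $f$.

The operator $D$ is a derivation of the product and of the bracket, and $\{\fm^{j+1},\cA_{x'}\}\subseteq\fm^j$. Generalized eigenvalues therefore add under both operations. By admissibility, this gives
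\[
P_\nu\cA\cdot P_{\nu'}\cA\subseteq P_{\nu+\nu'}\cA,\qquad\{P_\nu\cA,P_{\nu'}\cA\}\subseteq P_{\nu+\nu'}\cA
\]
whenever $P_\nu$ and $P_{\nu'}$ are nonzero. We set
\[
s_f=\sum_\nu\phi(\nu)P_\nu.
\]

The first property holds because $\phi$ is additive. The second holds because $D$ vanishes on $\cO_\U$. The weights on the abelian quotient in \eqref{eq:isotropy} are zero, so the trace of $s_f$ on $\cI/\cI^2$ is $\sum\phi(\lambda_i)=1$. Compatibility in $l$ follows from the description by generalized eigenspaces.
\end{proof}

\begin{lemma}\label{lem:compare}
On the open set where both $f$ and $f'$ are admissible, there is a unique section $a$ of $\cI/\cI^l$ such that $s_f-s_{f'}=H_a$.
\end{lemma}

\begin{proof}
\textbf{Uniqueness.} Suppose that $H_a=0$ on $\cA$, and that $a\in\cI^j/\cI^l$ with $1\le j<l$. The class of $a$ in $\cI^j/\cI^{j+1}\subseteq\Sym^j\fg$ is annihilated by all exact forms. The action is $\cO_\U$-linear in the form, so this class is annihilated by $\fg$. It therefore vanishes by Lemma~\ref{lem:invariants}. By induction on $j$, we get $a=0$.

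\medskip

\textbf{Existence.} By uniqueness, it suffices to work near a point $x$. Put $h=f'-f$ and $f_t=f+th$. The function $f_t$ is admissible at $x$ for all but finitely many $t\in\CC$. Choose a path from $0$ to $1$ avoiding these values. Along this path, the operators $D$, $P_\nu$ and $s$ attached to $f_t$ are defined on a fixed neighbourhood of $x$, and they depend holomorphically on $t$. Set
\[
h_0=P_0h,\qquad u=-\sum_{\nu\ne0}D^{-1}P_\nu h\in\cI/\cI^l,
\]
where $D^{-1}P_\nu$ is defined by the contour integral of $z^{-1}R(z)$. Then $\{u,f_t\}=h-h_0$, so
\[
\frac{dD}{dt}=H_h=H_{h_0}+[H_u,D],\qquad\frac{dR}{dt}=R\,H_{h_0}R+[H_u,R].
\]

The operator $H_{h_0}$ preserves each summand $P_{\nu'}\cA$. It follows that the integral of $R\,H_{h_0}R$ over the circle defining $P_\nu$ is zero. Indeed, on $P_{\nu'}\cA$ with $\nu'\neq\nu$, the integrand is holomorphic inside the circle. On $P_\nu\cA$ it is holomorphic outside the circle, and is $O(z^{-2})$ at infinity. (These statements can be checked on the finite-dimensional quotients used above, since $H_{h_0}$ vanishes on $\U$.)

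We conclude that $dP_\nu/dt=[H_u,P_\nu]$. As $s$ is a derivation of the bracket, this gives
\[
\frac{ds}{dt}=[H_u,s]=-H_{s(u)}.
\]
So we may take $a=\int_0^1s(u)\,dt$, integrating along the path.
\end{proof}

\subsection{The global construction}

\begin{proof}[Proof of Theorem~\ref{thm:identity}]
Cover $\Si$ by open sets carrying admissible functions $f_i$. We view $s_i=s_{f_i}$ as a local section of $\cT_\X/\cI^l\cT_\X$. By Lemma~\ref{lem:compare}, we have
\[
s_i-s_j=H_{a_{ij}}
\]
for a unique cochain $(a_{ij})$ with values in $\cI/\cI^l$. By uniqueness, it is a cocycle. Other choices of admissible functions replace $s_i$ by $s_i+H_{b_i}$ and $a_{ij}$ by $a_{ij}+b_i-b_j$, with $b_i\in\cI/\cI^l$.

\medskip

\textbf{Step 1: trivializing the cocycle.} Since $\cI\subseteq\cJ$, the forms $da_{ij}$ define a class in $\HH^1(\Si_{l-1},\Omega^1_\X|_{\Si_{l-1}})$. These classes do not depend on the choices, and they are compatible as $l$ varies. They therefore define an element of $\hH^1(\Omega^1_\X)$. Its image in $\HH^1(\Si,\Omega^1_\Si)$ is zero, because the $a_{ij}$ vanish on $\Si$. So the element itself is zero, by Lemma~\ref{lem:formal}. Hence
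\[
da_{ij}=\eta_i-\eta_j
\]
for local sections $\eta_i$ of $\Omega^1_\X|_{\Si_{l-1}}$. The first part of Lemma~\ref{lem:formal} shows that the $\eta_i$ are unique. It also shows that the two-forms $d\eta_i$, which glue on $\Si_{l-2}$, vanish there.

\medskip

\textbf{Step 2: construction of $\xi$ and $\alpha$.} The vector fields $s_i-\pi^\sharp\eta_i$ glue on $\Si_{l-1}$. The pullbacks of the $\eta_i$ to $\Y$ glue as well, because the $a_{ij}$ vanish on $\Y$. A change of admissible functions replaces $\eta_i$ by $\eta_i+db_i$, so it affects neither of these sections. Both are therefore compatible as $l$ varies.

By Lemma~\ref{lem:extend}, they come from elements $\xi\in\HH^0(\X,\cT_\X)$ and $\alpha\in\HH^0(\tY,\Omega^1_{\tY})$, which do not depend on $l$. Thus
\begin{equation}\label{eq:decomp}
s_i\equiv\xi+\pi^\sharp\eta_i\pmod{\cJ^{l-1}}.
\end{equation}

\medskip

\textbf{Step 3: the identities.} The field $s_i$ preserves the bracket of $\cA$, and $d\eta_i\equiv0$ modulo $\cJ^{l-2}$. So the Lie derivative of $\pi$ along $\xi$ vanishes modulo $\cJ^{l-2}$. This holds for every $l$, and hence $\xi$ is a Poisson vector field.

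Next, $s_i$ vanishes on $\U$. Restricting \eqref{eq:decomp} to $\U$ and letting $l$ grow, we obtain $\xi|_\U=-\pi^\sharp\alpha$. Together with \eqref{eq:modular}, this shows that $\dv_\mu\xi+\alpha(\zeta_\mu)$ is independent of $\mu$. It is therefore a holomorphic function on the connected manifold $\U$.

Along $\U$, the divergence of $s_i$ is its trace on $\cI/\cI^2$, which equals one. Now take the divergence of \eqref{eq:decomp} and restrict to $\U$. Since $\zeta_\mu$ is tangent to $\U$, we find
\[
1\equiv\dv_\mu\xi+\alpha(\zeta_\mu)\pmod{\cJ^{l-2}\cO_\U}
\]
for every $l$. The theorem follows.
\end{proof}

\section{Zeros and the leafwise K\"ahler--Ricci flow}\label{sec:zeros}

To apply Theorem~\ref{thm:identity}, we need zeros of $\pi$ inside prescribed modular subvarieties. Following \cite{DPPT1}, we reduce to a regular foliation with trivial canonical bundle. The smooth vector field $Z$ below is the one used by Hitchin \cite{Hitchin} to construct bihermitian metrics.

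We use the following special case of \cite[Theorem 4.1]{LZ}. Let $(\bL,\omega)$ be a complete K\"ahler manifold with $\Ric(\omega)=-\sqrt{-1}\partial\bar\partial u_0$. Assume that the curvature, the function $u_0$, and all their covariant derivatives are bounded. Then the K\"ahler--Ricci flow $\partial_t\omega_t=-\Ric(\omega_t)$ starting at $\omega$ has a solution for all $t\ge0$, with bounded curvature on finite time intervals. On such intervals the metrics are uniformly equivalent, the derivatives of the curvature are bounded \cite{Shi}, and the maximum principle holds for bounded subsolutions of the heat equation.

\begin{proposition}\label{prop:zeros}
Let $(\X,\pi)$ be a Fano Poisson manifold, and let $\M\subseteq\X$ be a minimal nonempty modular subvariety. Then $\M$ is either a modular abelian variety, or a point at which both $\pi$ and $\zeta$ vanish.
\end{proposition}

\begin{proof}
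By minimality, $\M$ is smooth and connected, and $\pi|_\M$ has constant rank $2r$. Likewise, the global multivector $\zeta_\mu\wedge\pi^r|_\M$ vanishes either everywhere or nowhere. We claim that $r=0$.

Suppose that $r>0$. Lemma~\ref{lem:bott}, applied to $\omega_\X^{-1}$, shows that $\zeta_\mu\wedge\pi^r$ vanishes nowhere on $\M$. It defines a regular foliation of dimension $p=2r+1$, and it is preserved by Hamiltonian flows. Let $\bL$ be a leaf of this foliation. On $\bL$ we use local coordinates in which
\[
\zeta_\mu\wedge\pi^r=\partial_1\wedge\dots\wedge\partial_p,\qquad\text{so that}\qquad\partial_i\pi^{ij}=0.
\]

Choose a hermitian metric on $\omega_\X$ such that $\omega=\sqrt{-1}\partial\bar\partial\log|\mu|^2$ is a K\"ahler form. For a K\"ahler metric $g$ on $\bL$, the function $u=\log\det(g_{i\bar j})$ is globally defined, and the Ricci form is $-\sqrt{-1}\partial\bar\partial u$. Since $\M$ is compact, $\omega|_\bL$ satisfies the hypotheses stated above. The resulting flow has the form
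\[
\omega_t=\omega+\sqrt{-1}\partial\bar\partial\varphi,\qquad\varphi=\int_0^tu\,dt'.
\]
We have $\partial_tu=\Delta u$, where $\Delta=g^{i\bar j}\partial_i\partial_{\bar j}$. This is minus the scalar curvature, so $u$, $\varphi$ and their gradients are bounded on finite time intervals. By the maximum principle, $u$ is bounded below uniformly in $t$.

By \eqref{eq:modular}, the formula
\[
Z=\zeta_\mu+\pi^\sharp\partial\left(\log|\mu|^2+\varphi\right)
\]
defines a smooth $(1,0)$-vector field on $\bL$, independent of $\mu$. It is bounded on finite time intervals. It satisfies $\nabla_{\bar m}Z^j=\pi^{ij}g_{i\bar m}$. Since $\pi$ is skew-symmetric and $\partial_i\pi^{ij}=0$, we obtain
\[
g^{k\bar m}\nabla_k\nabla_{\bar m}Z^j=\nabla_i\pi^{ij}=\pi^{ij}\partial_iu=\partial_tZ^j.
\]
The Bochner formula and the flow equation now give
\begin{align*}
\Delta|Z|^2&=|\nabla^{1,0}Z|^2+|\pi|^2+2\operatorname{Re}\langle\partial_tZ,Z\rangle-\Ric(Z,\bar Z),\\
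\partial_t|Z|^2&=2\operatorname{Re}\langle\partial_tZ,Z\rangle-\Ric(Z,\bar Z),
\end{align*}
where all norms are taken with respect to $\omega_t$. Therefore
\begin{equation}\label{eq:heat}
(\partial_t-\Delta)|Z|^2\le-|\pi|^2.
\end{equation}

In particular, $|Z|$ is bounded uniformly in $t$. On the other hand, we have $Z\wedge\pi^r=\zeta_\mu\wedge\pi^r$, whose squared norm is a constant multiple of $e^u$. Thus $|Z|^2|\pi|^{2r}$ is bounded below, and so $|\pi|^2\ge c$ for a constant $c>0$ independent of $t$. By \eqref{eq:heat} and the maximum principle,
\[
|Z|^2+ct\le\sup_{t=0}|Z|^2
\]
for all $t\geq 0$. This is absurd, so $r=0$.

It follows that $\zeta$ is a global vector field on $\M$. The Zariski closure of its flow in $\Aut^0(\M)$ is a connected commutative algebraic group. A closed orbit of this group is a modular subvariety, so it equals $\M$. Hence $\M$ is a point, or an abelian variety on which $\zeta$ is nonzero.
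\end{proof}

\section{Consequences for Bondal's conjecture}\label{sec:bondal}

We return to $\X=\PP^n$, viewed as the space of lines in $V=\CC^{n+1}$. Let $\Y$ have small boundary, and let $\xi$ and $\alpha$ be as in Theorem~\ref{thm:identity}. Let $A\in\mathfrak{sl}(V)$ be the matrix inducing $\xi$.

\begin{lemma}\label{lem:eigenvalue}
If $\pi$ and $\zeta$ vanish at $z\in\Y$, then $z$ is an eigenline of $A$ with eigenvalue $-1/(n+1)$.
\end{lemma}

\begin{proof}
Let $\mu$ be any volume form near $z$. The flow of $\zeta_\mu$ fixes $z$, and it lifts to each of the blowups that make up $\tY\to\Y$. If a flow fixes a point, then it acts linearly on the projective fibre of an invariant blowup over that point, and so it has a fixed point in that fibre. By induction, the lift of $\zeta_\mu$ vanishes at some $\tilde z\in\tY$ over $z$.

The identity $\dv_\mu\xi+\alpha(\zeta_\mu)=1$ extends to $\tilde z$ by continuity, since $\alpha$ is holomorphic on $\tY$. Hence $(\dv_\mu\xi)(z)=1$. This holds for every $\mu$, and $\dv_{h\mu}\xi=\dv_\mu\xi+\xi(\log h)$. It follows that $\xi(z)=0$.

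So $z$ is an eigenline of $A$, say with eigenvalue $a$. The divergence of $\xi$ at $z$ is the trace of $A$ on $\operatorname{Hom}(z,V/z)$, which is $-(n+1)a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
The group $\Aut(\X,\pi)$ is algebraic, so the semisimple part $A_s$ of $A$ lies in the Lie algebra of one of its maximal tori $\T$. After lifting $\T$ to $\mathrm{SL}(V)$, we decompose $V=\bigoplus V_w$ into weight spaces. Since $\Y$ is strong, it is $\T$-invariant. Let $\Sigma$ be the set of weights that occur in its linear span.

\medskip

\textbf{Case 1: $A_s$ acts by $-1/(n+1)$ on $V_w$ for all $w\in\Sigma$.} Then $A_s\ne0$. The torus generated by $A_s$ is therefore nontrivial, and it fixes the span of $\Y$ pointwise. By Lemma~\ref{lem:corank}, this span has dimension at least $2r+3$. So (B) holds.

\medskip

\textbf{Case 2: $A_s$ has a different eigenvalue on $V_w$ for some $w\in\Sigma$.} First note that $\alpha\ne0$. Otherwise $\xi$ would vanish along $\Y$ with divergence one, and we would be in Case 1.

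The eigenvalue of $A_s$ depends linearly on $w$, so we may take $w$ to be a vertex of the convex hull of $\Sigma$. Choose a one-parameter subgroup of $\T$ whose minimum on $\Sigma$ is attained only at $w$. The set $\Y_w=\Y\cap\PP(V_w)$ is nonempty, since it contains the limit of a general point of $\Y$ under this subgroup.

We claim that $\Y_w$ is modular. Consider the affine chart where a coordinate on $V_w$ is nonzero. The coordinate ring of $\Y$ in this chart is graded by the one-parameter subgroup, with all degrees of the same sign. The ideal of $\Y_w$ is the sum of the parts of nonzero degree. The Poisson bracket has degree zero, and so does the modular vector field of the standard volume form of the chart. Hence this ideal is a Poisson ideal preserved by the modular vector field, as claimed.

By Lemma~\ref{lem:eigenvalue}, there is no point of $\Y_w$ at which both $\pi$ and $\zeta$ vanish. Proposition~\ref{prop:zeros} then provides a modular abelian variety in $\Y_w$, and it is fixed pointwise by $\T$. So (A) holds.
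\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}]
Let $\W$ be a strong subvariety with $\dim\W>2k$, and suppose that $\dim(\W\cap\D_{2k})\le2k$. Choose $\Y\subseteq\W$ minimal among the strong subvarieties of dimension greater than $2k$. It is irreducible and is not contained in $\D_{2k}$, so its generic rank satisfies $2r\ge2k+2$. Its proper strong subvarieties have dimension at most $2k\le2r-2$. Thus $\Y$ has small boundary, and Theorem~\ref{thm:dichotomy} applies.

In case (A), the Poisson structure is elliptic. In case (B), a subgroup $\CC^*$ fixes pointwise a linear subspace of dimension at least $2r+3\ge2k+5$. This proves Theorem~\ref{thm:main}, and the first case of the corollary follows at once.

In the second case of the corollary, (A) is impossible, because the fixed locus of a maximal torus contains no abelian variety of positive dimension. Case (B) is also impossible, because every subgroup $\CC^*$ is itself a maximal torus.
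\end{proof}

\begin{remark}
Two further constraints apply to the cases left open. First, by \cite[Proposition 4.1]{DPPT2}, a subvariety with small boundary has no algebraic leaf of maximal dimension.

Second, suppose that $n$ is the smallest dimension in which Conjecture~\ref{conj} fails on a projective space, and that (B) holds. The component of the fixed locus containing $\Y$ cannot be a Poisson subspace, as it would be a smaller counterexample. Consequently, two of the weights of $\CC^*$ on its normal bundle must be opposite.
\end{remark}

\end{document}
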